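\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\let\phi\varphi
\let\epsilon\varepsilon
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\O{\mathcal{O}}
\def\calG{\mathcal{G}}
\def\PSL{\mathsf{PSL}_2(\Z)}
\def\PGL{\mathsf{PGL}_2(\Z)}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}

\title{Asymptotic enumeration and generic properties\\ of subgroups of virtually free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For every finitely generated virtually free group that is not virtually cyclic, we prove an asymptotic formula for the number of subgroups of index $n$, and for the number of finitely generated subgroups whose Stallings graph has size $n$. We also show that a uniformly random such subgroup converges in distribution as $n$ grows in a residue class. The dependence of the formula on a residue class cannot be avoided in general. When torsion elements have finite centralizers, the formula for the index is explicit and has no such dependence.

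The proofs rest on a decomposition of Stallings graphs into tiles, and on a general asymptotic theorem for positive multiple sums of ratios of factorials.
\end{abstract}

\section{Introduction}

How many subgroups of a given index does a group have, and what does a typical one look like? The answers of Hall \cite{Hall} and Newman \cite{Newman} to the first question, for free groups and for the modular group $\PSL$, are among the origins of the theory of subgroup growth \cite{LS}. These groups are virtually free. This paper deals with the whole class of finitely generated virtually free groups, and with their finitely generated subgroups, of finite index or not.

Let $G$ be such a group, not virtually cyclic, and let $s_n$ be the number of its subgroups of index $n$. Our main result (Theorem~\ref{thm: main}) is that
\begin{equation}\label{eq: main}
s_n \;\sim\; C\; n^{\tau n}\, e^{Q(n)}\, n^{\kappa}\,(\log n)^j .
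\end{equation}
Here $\tau$ is a positive rational number and $Q$ is a finite linear combination of powers $n^\alpha$ with rational exponents $0<\alpha\le1$. The numbers $C>0$, $\kappa\in\Q$ and $j\in\N$ depend only on the class of $n$ modulo a fixed integer $q$.

A formula of the same shape holds for all finitely generated subgroups, counted by the size of their Stallings graphs. This way of counting was introduced by Bassino, Nicaud and Weil for free groups \cite{BNW08} and for $\PSL$ \cite{BNW21}, and the resulting random subgroups are studied in \cite{BMNVW,BNW23}. The last of these papers, which is our starting point, observes how little is known about generic subgroups once one leaves free groups. We prove a convergence law for every $G$, in both models (Theorem~\ref{thm: convergence}). The probability that a random subgroup contains some given elements and avoids some others has a limit along each class modulo $q$, and so does the distribution of its normalized combinatorial type.

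The main earlier result on $s_n$ is M\"uller's asymptotic formula for free products of finite groups and infinite cyclic groups \cite{Muller96}. Random subgroups and random actions of these free products are by now well understood, see \cite{MSP,PZ,BJ}. For an arbitrary virtually free group, M\"uller counted the \emph{free} subgroups of finite index \cite{Muller91}, and Schlage-Puchta \cite{SP} showed that $\limsup\log s_n/(n\log n)$ is the value of a linear program. This value is our $\tau$. To our knowledge, no asymptotic equivalent of $s_n$ was available in that generality, and the enumeration by size had only been carried out for free groups and for $\PSL$.

Amalgamation creates phenomena that do not occur in free products. We give an amalgam of two finite groups for which $s_{n+1}/s_n$ tends to $0$ along an arithmetic progression, and whose random actions on $n$ points are generically intransitive for most residues of $n$ (Example~\ref{ex: periodic}). There is no zero-one law either (Example~\ref{ex: half}). Both phenomena require a non-trivial torsion element with an infinite centralizer. When there is none, we express all the parameters in \eqref{eq: main} except $C$ through the Euler characteristic, the first Betti number and the finite subgroups of $G$ (Theorem~\ref{thm: explicit}). This extends the formulas of Newman and M\"uller.

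The difficulty is the following. In a free product the factors act independently, and each is handled by a saddle point computation in one variable. In general the actions of the vertex groups must agree on the edge groups. The number of actions is then a sum, over the lattice points of a polytope, of terms with factorials in both numerator and denominator. These terms need not be log-concave. Their maximum may be degenerate or lie on the boundary, and its coordinates may grow like different powers of $n$. Moreover the transitive actions, which are the ones we want, may form a vanishing proportion of all actions.

We handle these problems with a result which may be useful elsewhere: every positive sum of this kind, even with the absolute value of a polynomial as a weight, is on each residue class either eventually zero or of the form \eqref{eq: main} (Proposition~\ref{prop: sums}). For \emph{balanced} sums, in which the arguments of the factorials have the same total above and below the fraction bar, asymptotic expansions come from the theory of $G$-functions \cite{Garoufalidis}. Our sums are not balanced. The key observation is that the logarithm of the summand, given by Stirling's formula, is essentially a subanalytic function on the region that matters. This gives access to the theorem of Comte, Lion and Rolin on volumes \cite{CLR}. The polynomial weights then absorb the cancellations which occur when we discard disconnected graphs.

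\paragraph{Organization of the paper}
Section~\ref{sec: prelim} defines Stallings graphs and their size in a virtually free group. In Section~\ref{sec: tiles} we count the graphs made of a given collection of tiles, and we describe a move which adjusts the size of a connected graph. Section~\ref{sec: connected} passes from all graphs to connected ones. The main theorems are stated and proved in Section~\ref{sec: results}, which ends with the proof of Proposition~\ref{prop: sums}.

\medskip

Some questions remain. In general our proof gives the existence of $C$, $\kappa$ and $j$ but no closed expression for them, and we do not know a group for which $j>0$. Also, almost malnormality, which is negligible in $\PSL$ \cite{BNW23}, is not a local property and is not covered by our convergence law.

\section{Preliminaries}\label{sec: prelim}

Throughout the paper, $G$ is an infinite, finitely generated, virtually free group which is not virtually cyclic. It is the fundamental group of a finite connected graph of finite groups $\calG$ \cite{KPS,Serre}. We fix a base vertex $v_0$ and orient each edge $e$, from $e^-$ to $e^+$. A \emph{cell} $\sigma$ is a vertex or an edge. We write $G_\sigma$ for its group, and we let $\epsilon_\sigma=1$ for a vertex and $\epsilon_\sigma=-1$ for an edge. The Euler characteristic $\chi(G)=\sum_\sigma\epsilon_\sigma/|G_\sigma|$ is negative. For an arbitrary finite connected graph of finite groups with fundamental group $J$, the same sum $\chi(J)$ equals $1/|J|$ if $J$ is finite, and is at most $0$ otherwise.

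The group $G$ acts on its Bass--Serre tree $T$. After deleting superfluous vertices of $\calG$, we assume that $T$ has no leaf. Then a group acting on $T$ with finite quotient preserves no proper subtree, since a vertex farthest from that subtree would be a leaf. Let $K$ be the kernel of the action of $G$. It is a normal subgroup of every $G_\sigma$. A finite normal subgroup fixes an invariant subtree, so $G/K$ has no non-trivial finite normal subgroup.

A \emph{$\calG$-graph} $X$ consists of a finite right $G_\sigma$-set $X_\sigma$ for each cell $\sigma$, and of $G_e$-equivariant injections $X_e\to X_{e^-}$ and $X_e\to X_{e^+}$ for each edge $e$. The orbits in the sets $X_v$ and $X_e$ are the vertices and edges of an ordinary graph, to which words such as \emph{connected} refer. An edge is \emph{non-separating} if it lies on a cycle. A \emph{root} is an element of $X_{v_0}$. We call $X$ a \emph{cover of degree $n$} if all the $X_\sigma$ have $n$ elements. Covers of degree $n$ correspond to $G$-sets with $n$ elements, and connected covers to transitive $G$-sets.

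A \emph{tile} over a vertex $v$ is a transitive $G_v$-set $O$, together with a $G_e$-invariant subset $O_e^\pm$ for each edge $e$ and sign $\pm$ such that $e^\pm=v$. Each vertex of a $\calG$-graph is a tile, where $O_e^\pm$ is the part of $O$ in the image of $X_e\to X_{e^\pm}$. The tile is \emph{full} if every $O_e^\pm$ equals $O$. Its \emph{valence} is $\sum[G_v:G_e]\,|O_e^\pm|/|O|$, the sum being over the same pairs $(e,\pm)$.

Choose a spanning tree of $\calG$ and corresponding lifts $\tilde\sigma$ of the cells to $T$, so that $G_\sigma$ is the stabilizer of $\tilde\sigma$. If $H\le G$ is finitely generated, it acts with finite quotient on the convex hull $T_H$ of $H\tilde v_0$. The \emph{Stallings graph} $X(H)$ is defined by
$$X_\sigma(H)=\{Hg\mid g\tilde\sigma\in T_H\}.$$
Its injections are inclusions or right multiplications by stable letters, and its root is the coset $H$.

\begin{proposition}\label{prop: dictionary}
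The map $H\mapsto X(H)$ is a bijection from the finitely generated subgroups of $G$ to the isomorphism classes of connected rooted $\calG$-graphs in which every tile, except possibly that of the root, has valence at least $2$. The subgroups of index $n$ correspond to the connected rooted covers of degree $n$.
\end{proposition}

\begin{proof}
By the covering theory of graphs of groups \cite{Bass}, connected rooted $\calG$-graphs correspond to pairs $(H,T')$, where $T'\ni\tilde v_0$ is a subtree on which $H\le G$ acts with finite quotient. The valence of a tile is that of the corresponding vertices of $T'$. The tree $T_H$ has no leaf outside $H\tilde v_0$. If $T'\ne T_H$, a vertex of $T'$ farthest from $T_H$ is such a leaf. This proves the first statement. The second holds because $H$ has finite index exactly when $T_H=T$.
\end{proof}

We treat two models together. In the \emph{size model}, a tile is \emph{admissible} if it has valence at least $2$. In the \emph{index model}, all tiles, including that of the root, are required to be full, and all full tiles are admissible. An unrooted $\calG$-graph, not necessarily connected, is \emph{closed} if all its tiles are admissible.

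A \emph{size} is a function $\|X\|=\sum_\sigma\omega_\sigma|X_\sigma|$, where the $\omega_\sigma$ are integers with sum $1$, which is positive on Stallings graphs and on non-empty closed graphs. We fix one, and the size of $H$ is $\|X(H)\|$. For a subgroup of finite index, the size equals the index. From now on, $s_n$ denotes the number of subgroups of size $n$ in the model under consideration.

\begin{example}
A size always exists. Give weight $1$ to the vertices, $-1$ to the edges of the spanning tree and $0$ to the other edges. The elements of $X$ lying over the spanning tree form a forest, and $\|X\|$ is its number of components. The size of $H$ is then the number of cosets in $\bigcup_vX_v(H)$. For a free group and a bouquet of circles, this is the number of vertices of the graph of Stallings \cite{Stallings}. For amalgams, compare with the graphs of Markus-Epstein \cite{ME}.

For $\PSL$, let $\calG$ be a path with vertex groups $\Z_2$, $1$, $\Z_3$. Take the middle vertex as $v_0$, and give weight $1$ to it and $0$ to all other cells. This yields the size used in \cite{BNW21,BNW23}.
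\end{example}

\section{Tiles and moves on $\calG$-graphs}\label{sec: tiles}

In this section we view $\calG$-graphs as assemblies of tiles. We first count these assemblies, and then show how to change their size without disconnecting them.

\subsection{Graphs of a given combinatorial type}

The \emph{ports} of a tile are the $G_e$-orbits in its subsets $O_e^\pm$, and they carry the sign $\pm$. The \emph{kind} of a port, or of an edge of a $\calG$-graph, consists of $e$ and the isomorphism class of the $G_e$-orbit. A $\calG$-graph is obtained from its tiles by gluing each negative port to a positive port of the same kind, through an equivariant bijection.

Let $\Theta$ be the finite set of isomorphism classes of admissible tiles. We write $a_\theta$ and $a_\alpha$ for the numbers of automorphisms of a tile $\theta$ and of a port of kind $\alpha$. The \emph{combinatorial type} of a closed graph is the vector $\xi\in\N^\Theta$ which counts its tiles. A vector of $\Z^\Theta$ is \emph{balanced} if, for each $\alpha$, it has equally many negative and positive ports of kind $\alpha$. This number is written $m_\alpha(\xi)$. The balanced vectors form a lattice $\Lambda$, and the set of types is $\Xi=\Lambda\cap\N^\Theta$. The size is a linear function $\|\xi\|$ of the type. So is the number of edges minus the number of vertices, which we denote by $\beta(\xi)$.

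Let $h(\xi)$ be the sum of $1/|\Aut X|$ over the isomorphism classes of closed graphs $X$ of type $\xi$, and let $c(\xi)$ be the same sum over connected ones. Dividing the number of gluings by the number of automorphisms of the disjoint union of the tiles, we get
\begin{equation}\label{eq: h}
h(\xi)=\frac{\prod_\alpha a_\alpha^{m_\alpha(\xi)}\,m_\alpha(\xi)!}{\prod_\theta a_\theta^{\xi_\theta}\,\xi_\theta!}\qquad(\xi\in\Xi).
\end{equation}
For covers this way of counting is classical, see \cite{Muller91,SP}.

We need a rooted version. A \emph{pattern} $Y$ is a connected assembly of one rooted tile and finitely many admissible tiles, in which some ports may be left unglued. A rooted graph \emph{contains} $Y$ if it is obtained from $Y$ by adding admissible tiles and gluing all remaining ports. The copy of $Y$ is unique, because $Y$ is rooted and connected. Let $\Xi^Y\subset\N^\Theta$ be the set of possible vectors of added tiles. If it is not empty, it consists of the non-negative points in a coset of $\Lambda$. By the size of an element of $\Xi^Y$ we mean that of the whole graph, including $Y$.

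Define $h^Y(\xi)$ and $c^Y(\xi)$ as above, for graphs containing $Y$. Then $h^Y(\xi)$ is again given by \eqref{eq: h}, where $m_\alpha$ now also counts the unglued ports of $Y$. Connected rooted graphs have no non-trivial automorphism, so $c^Y(\xi)$ is a number of subgroups. The decomposition into components gives
\begin{equation}\label{eq: series}
\sum h(\xi)z^\xi=\exp\Big(\sum c(\xi)z^\xi\Big),\qquad
\sum h^Y(\xi)z^\xi=\Big(\sum c^Y(\xi)z^\xi\Big)\Big(\sum h(\xi)z^\xi\Big).
\end{equation}
We write $h_n$, $c_n$, $h_n^Y$, $c_n^Y$ for the sums over the types of size $n$. Thus $s_n$ is the sum of the $c_n^Y$ over the patterns $Y$ consisting of one rooted tile with no port glued. In the index model, $s_n=nc_n$.

The monoid $\Xi$ is finitely generated, and the size is positive on its generators. Hence the size is positive on the non-zero vectors of the real cone spanned by $\Xi$. By Dickson's lemma, $\Xi^Y$ is a finite union of translates of $\Xi$. In particular, a type of size $n$ has coordinates $\O(n)$, and there are polynomially many such types. We define the rational number
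$$\tau=\max\{\beta(\xi)/\|\xi\|\ :\ \xi\in\Xi,\ \xi\ne0\}.$$
A cover on which every $G_\sigma$ acts freely shows that $\tau\ge-\chi(G)>0$. Since $\log k!=k\log n+\O(n)$ for $k=\O(n)$, we have
\begin{equation}\label{eq: crude}
\log h(\xi)=\beta(\xi)\log n+\O(n)\qquad\text{uniformly for }\|\xi\|=n.
\end{equation}

\subsection{The exchange move}

Given two edges of the same kind in a $\calG$-graph, identify them by an equivariant bijection and swap their positive ends. We call this an \emph{exchange}. It is a relative of the joining of coset diagrams \cite{Conder}. An exchange preserves the tiles and the number of edges of each kind, and it is undone by another exchange.

Suppose that $X$ and $X'$ are connected, and that we exchange a non-separating edge of $X$ with an edge of $X'$. The result is connected. Indeed, $X$ minus its edge is connected, and each component of $X'$ minus its edge is joined to it by one of the two new edges.

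\begin{lemma}\label{lem: connector}
Let $\alpha$ be a kind of edge on which $K$ acts trivially. For every large enough $d$, there is a connected cover of degree $d$ with an edge of kind $\alpha$.
\end{lemma}

\begin{proof}
Replacing $G$ by $G/K$, we assume that $G$ has no non-trivial finite normal subgroup. Let $F$ be a free normal subgroup of finite index, of rank $r\ge2$. Its centralizer is normal and meets $F$ trivially, so it is trivial, and $G/F$ embeds in $\Out(F)$. The kernel of $\Out(F)\to\mathsf{GL}_r(\Z)$ is torsion-free \cite{BT}. Hence, for a large prime $p$, the group $G/F$ acts faithfully on $M=F/F_p\cong\Z_p^r$, where $F_p=F^p[F,F]$. By the Schur--Zassenhaus theorem, $G/F_p\cong M\rtimes G/F$.

The affine action on $M$ gives a connected cover $Z_p$ of degree $p^r$. A non-trivial torsion element of $G$ has a non-trivial linear part, so it fixes at most $p^{r-1}$ points. Call a cell \emph{free} if it is a free orbit. Then $Z_p$ has $\O(p^{r-1})$ non-free cells, and $-\chi(G)p^r+\O(p^{r-1})$ edges outside a spanning tree. For large $p$ it therefore has a free non-separating edge.

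Let $\alpha$ be given by the $G_e$-set $S\backslash G_e$, and let $Z$ be the cover associated with the subgroup $F_pS$. As $F_pS\cap G_e=S$, it has an edge of kind $\alpha$. A non-trivial torsion element of $G$ has at least $p$ conjugates in $G/F_p$, so it fixes a proportion at most $|S|/p$ of the cosets of $F_pS$. For large $p$, the cover $Z$ thus has a free edge over every edge of $\calG$.

Fix such a $Z$ and two distinct large primes $p_1$ and $p_2$. By exchanges along free edges, we can attach to $Z$ any number of copies of $Z_{p_1}$ and $Z_{p_2}$ and stay connected. Since $p_1^r$ and $p_2^r$ are coprime, this produces every large degree.
\end{proof}

\section{Asymptotic properties of connected graphs}\label{sec: connected}

A \emph{scale} is a function $n^{\tau'n}e^{Q(n)}n^\kappa(\log n)^j$, where $\tau',\kappa\in\Q$, $j\in\N$, and $Q$ is a finite real linear combination of powers $n^\alpha$ with $\alpha\in\Q\cap(0,1]$. The ratio of two distinct scales tends to $0$ or to infinity. A non-negative sequence is \emph{$q$-regular} if, on each residue class modulo $q$, it is either eventually zero or equivalent to a positive multiple of a scale. Finite sums of $q$-regular sequences are $q$-regular. A bounded ratio of $q$-regular sequences converges on each residue class.

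Our analytic tool is the following statement, proved in Section~\ref{sec: proof sums}.

\begin{proposition}\label{prop: sums}
Let $N,\ell_1,\dots,\ell_m$ be affine functions on $\R^d$ with integer coefficients. Suppose that the linear part of $N$ is positive at every non-zero vector at which the linear parts of all the $\ell_i$ are non-negative. Let $\epsilon_1,\dots,\epsilon_m$ be integers, $\lambda$ a real affine function and $p$ a real polynomial. Then the sequence
$$S(n)=\sum_{\substack{\xi\in\Z^d,\ N(\xi)=n\\ \ell_1(\xi),\dots,\ell_m(\xi)\ge0}}|p(\xi)|\;e^{\lambda(\xi)}\prod_{i=1}^m\ell_i(\xi)!^{\,\epsilon_i}$$
is $q$-regular, for an integer $q$ which depends only on the linear part of $N$ and on the set of linear parts of the $\ell_i$.
\end{proposition}

We will apply it to cosets of $\Lambda$, with $N$ the size. The $\ell_i$ will always include the coordinates $\xi_\theta$, so that the hypothesis holds, and their linear parts will be among the $\pm\xi_\theta$ and $\pm m_\alpha$. We fix one integer $q$ which is valid for all these applications.

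\subsection{The number of subgroups up to a polynomial factor}

By \eqref{eq: h} and Proposition~\ref{prop: sums}, the sequence $h_n$ is $q$-regular. By \eqref{eq: crude}, the largest of its scales has the form $\Phi(n)n^\kappa(\log n)^j$, where
$$\Phi(n)=n^{\tau n}e^{Q(n)}.$$
This defines $Q$. Equivalently, $\log\Phi(n)$ is the maximum of $\log h(\xi)$ over $\|\xi\|\le n$, up to $\O(\log n)$. Note that $\Phi(n)/\Phi(n-1)$ is of order $n^\tau$.

Bounded shifts of the arguments in \eqref{eq: h} change its value by a polynomial factor, and $\Xi^Y$ is a finite union of translates of $\Xi$. So, for each pattern $Y$, there is a constant $C$ such that
$$h_n,\ h_n^Y\ \le\ w_n:=Cn^C\Phi(n)\qquad(n\ge1).$$
The next estimate is standard for rapidly growing sequences, see \cite{Bender}.

\begin{lemma}\label{lem: compositions}
For every $A>0$ there is $k_0$ such that the sum of the products $w_{n_1}\cdots w_{n_r}$, over all compositions $n=n_1+\dots+n_r$ whose parts are at most $n-k_0$, is $\O(n^{-A}\Phi(n))$.
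\end{lemma}

\begin{proof}
We first note that $\sum_{i=k}^{n-k}w_iw_{n-i}=\O(w_{n-k})$ for fixed $k\ge1$. Indeed, $w$ is eventually log-convex. So, for a large fixed $k'$, the terms with $k'\le i\le n-k'$ add up to at most $nw_{k'}w_{n-k'}=\O(w_{n-k})$. Each of the finitely many other terms is $\O(w_{n-k})$.

Let $W_n$ be the sum over all compositions of $n$. Then $W_n=w_n+\sum_{0<i<n}w_iW_{n-i}$, and the case $k=1$ gives $W_n=\O(w_n)$ by induction. A composition whose parts are at most $n-2k$ has a partial sum in $[k,n-k]$. These compositions thus contribute at most $\sum_{i=k}^{n-k}W_iW_{n-i}=\O(n^{C-\tau k}\Phi(n))$. Take $k$ large and $k_0=2k$.
\end{proof}

Separating the closed graphs which have a component of size greater than $n-k_0$, we deduce from \eqref{eq: series} that
\begin{equation}\label{eq: giant}
h_n=\sum_{0\le k<k_0}h_k\,c_{n-k}+\O(n^{-A}\Phi(n)).
\end{equation}

\begin{proposition}\label{prop: lower}
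There is a constant $C'$ such that $n^{-C'}\Phi(n)\le s_n\le n^{C'}\Phi(n)$ for all large $n$.
\end{proposition}

\begin{proof}
The upper bound follows from $c_n^Y\le h_n^Y$. On some residue class modulo $q$, we have $h_n\ge n^{-\O(1)}\Phi(n)$. Apply \eqref{eq: giant} with $A$ large. It follows that every far enough interval of length $k_0+q$ contains an integer $m$ such that $c_m\ge m^{-\O(1)}\Phi(m)$. By \eqref{eq: crude}, the types with $\beta\le\tau m/2$ contribute a negligible part of $c_m$. So there are at least $m^{-\O(1)}\Phi(m)$ isomorphism classes of connected closed graphs $X$ of size $m$ with $\beta(X)>\tau m/2$.

Such a graph has a non-separating edge. Moreover $K$ acts trivially on it. Indeed, by normality and connectedness, all the $K$-orbits in $X$ have the same cardinality $k$. The quotient $X/K$ is a closed graph of size $m/k$ with the same underlying graph. So $\beta(X)\le\tau m/k$, and $k=1$.

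Let $d_0$ be such that Lemma~\ref{lem: connector} applies to all $d\ge d_0$ and all the kinds concerned. Given a large $n$, choose $m$ as above with $d_0\le n-m\le d_0+k_0+q$. Exchange a non-separating edge of $X$ with an edge of a connected cover of degree $n-m$, and choose a root. We obtain a Stallings graph of size $n$. Since $X$ is recovered as a component after one exchange, each Stallings graph arises from $\O(n^2)$ graphs $X$. This proves the lower bound.
\end{proof}

\subsection{Discarding disconnected graphs}

The relations \eqref{eq: series} express $c_n^Y$ as an alternating sum, whose leading terms may cancel. To avoid this problem, we perform the cancellation for each type separately.

\begin{proposition}\label{prop: regular}
Let $Y$ be a pattern, $p$ a monomial in the $\xi_\theta$, and $A>0$. The sum of $p(\xi)c^Y(\xi)$, over the $\xi\in\Xi^Y$ of size $n$, differs from a $q$-regular sequence by $\O(n^{-A}\Phi(n))$.
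\end{proposition}

\begin{proof}
By \eqref{eq: series},
$$c^Y(\xi)=\sum_{r\ge0}(-1)^r\sum_{\xi=\xi_0+\dots+\xi_r}h^Y(\xi_0)\,h(\xi_1)\cdots h(\xi_r),$$
where $\xi_0\in\Xi^Y$ and $\xi_1,\dots,\xi_r\in\Xi\setminus\{0\}$. The sizes of the $\xi_i$ form a composition of $n$. Let $k_0$ be given by Lemma~\ref{lem: compositions} for the exponent $A+\deg p$, and let $n>2k_0$. The terms in which some $\xi_i$ has size greater than $n-k_0$ add up to
$$\rho(\xi)=\sum_{\eta\in\Xi}b(\eta)\,h^Y(\xi-\eta)+\sum_{\eta\in\Xi^Y}b'(\eta)\,h(\xi-\eta).$$
Here both sums are over the finitely many $\eta$ of size less than $k_0$, the coefficients do not depend on $\xi$, and a term is zero if $\xi-\eta$ has a negative coordinate. Since $c^Y(\xi)\ge0$, we have $\big|c^Y(\xi)-|\rho(\xi)|\big|\le|c^Y(\xi)-\rho(\xi)|$. Lemma~\ref{lem: compositions} therefore gives
$$\sum p(\xi)c^Y(\xi)=\sum|p(\xi)\rho(\xi)|+\O(n^{-A}\Phi(n)).$$

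Up to a constant factor, each term of $\rho(\xi)$ is obtained from the formula \eqref{eq: h} for $h^Y(\xi)$ by decreasing the arguments of the factorials by constants. Let $L$ exceed all these constants. Split $\Xi^Y$ into finitely many parts, according to the values of $\min(\xi_\theta,L)$ and $\min(m_\alpha,L)$. On each part, the arguments smaller than $L$ are constant, and
$$\rho(\xi)=p_1(\xi)\;\frac{\prod_{\alpha:\,m_\alpha\ge L}a_\alpha^{m_\alpha}\,(m_\alpha-L)!}{\prod_{\theta:\,\xi_\theta\ge L}a_\theta^{\xi_\theta}\,\xi_\theta!}$$
for some polynomial $p_1$. The inequalities defining the part can be included among the $\ell_i$ of Proposition~\ref{prop: sums}, with exponent $0$. So the sum of $|p\rho|$ over each part is $q$-regular.
\end{proof}

\section{Number and generic properties of subgroups}\label{sec: results}

We can now state our main results. Recall that $G$ is any finitely generated virtually free group which is neither finite nor virtually cyclic. The first two theorems hold both for subgroups of index $n$ and for finitely generated subgroups of size $n$, with parameters depending on the model.

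\begin{theorem}\label{thm: main}
There exist an integer $q\ge1$, a rational number $\tau>0$ and a finite real linear combination $Q(n)$ of powers $n^\alpha$, $\alpha\in\Q\cap(0,1]$, with the following property. For each residue $r$ modulo $q$, there are $C_r>0$, $\kappa_r\in\Q$ and $j_r\in\N$ such that
$$s_n\sim C_r\,n^{\tau n}\,e^{Q(n)}\,n^{\kappa_r}(\log n)^{j_r}\qquad(n\to\infty,\ n\equiv r\bmod q).$$
\end{theorem}

\begin{theorem}\label{thm: convergence}
Let $H_n$ be uniformly random among these $s_n$ subgroups, and let $n$ tend to infinity in a residue class modulo $q$. For all finite subsets $U$ and $U'$ of $G$, the probability that $H_n$ contains $U$ and is disjoint from $U'$ converges. Moreover, if $\xi(H_n)$ counts the tiles of $X(H_n)$ other than that of the root, then $\xi(H_n)/n$ converges in distribution.
\end{theorem}

\begin{theorem}\label{thm: explicit}
Suppose that every non-trivial torsion element of $G$ has a finite centralizer, and let $b=\dim H_1(G;\Q)$. There is $C>0$ such that the number of subgroups of index $n$ satisfies
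$$s_n\sim C\,n^{(b+1)/2}\Big(\frac ne\Big)^{-\chi(G)n}\exp\Big(\sum_{L\ne1}\frac{n^{1/|L|}}{[N_G(L):L]}\Big),$$
where $L$ runs over the conjugacy classes of non-trivial finite subgroups. Moreover, the number of cosets of $H_n$ fixed by $L$, divided by $n^{1/|L|}$, tends to $1$ in probability.
\end{theorem}

For instance, $\PGL=(\Z_2\times\Z_2)*_{\Z_2}S_3$ satisfies this hypothesis, and for this group
$$s_n\sim C\,n^{1/2}\,(n/e)^{n/12}\exp\big(\tfrac32n^{1/2}+\tfrac12n^{1/3}+n^{1/4}+n^{1/6}\big).$$

Theorems~\ref{thm: main} and~\ref{thm: convergence} follow quickly from Section~\ref{sec: connected}, see Section~\ref{sec: general}. Theorem~\ref{thm: explicit} requires us to locate the dominant types, which is done in Section~\ref{sec: explicit}. Section~\ref{sec: examples} shows what can happen without its hypothesis. The proof of Proposition~\ref{prop: sums} comes last.

\subsection{Arbitrary virtually free groups}\label{sec: general}

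\begin{proof}[Proof of Theorem~\ref{thm: main}]
Apply Proposition~\ref{prop: regular} to each rooted tile, with $p=1$ and with $A$ larger than the constant $C'$ of Proposition~\ref{prop: lower}. The error is $o(s_n)$, so $s_n$ is $q$-regular. By Proposition~\ref{prop: lower} again, $s_n$ is eventually positive, and each of its scales has the form $\Phi(n)n^\kappa(\log n)^j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: convergence}]
Let $Y$ be a pattern and $p$ a monomial. The sequence $s_n^{-1}\sum p(\xi/n)c^Y(\xi)$, where the sum is over the types of size $n$, is bounded. By Propositions~\ref{prop: lower} and~\ref{prop: regular}, it differs by $o(1)$ from a ratio of $q$-regular sequences. So it converges on each residue class. Summing over the rooted tiles $Y$, we see that all the moments of the bounded vector $\xi(H_n)/n$ converge. This proves the second statement. Taking $p=1$, we see that the probability that $X(H_n)$ contains $Y$ converges.

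Let $J=\langle U\rangle$. Then $J\le H$ if and only if there is a root-preserving morphism $X(J)\to X(H)$, and this morphism is unique. The tiles which meet its image, glued along the edges of the image, form a pattern. Only finitely many patterns arise in this way. We have $J\le H$ exactly when $X(H)$ contains one of them, and by uniqueness it cannot contain two. Thus the probability that $U\subset H_n$ converges. Inclusion-exclusion over the subsets of $U'$ completes the proof.
\end{proof}

\subsection{Groups whose torsion elements have finite centralizers}\label{sec: explicit}

In this section we work in the index model, under the hypothesis of Theorem~\ref{thm: explicit}. Every non-trivial finite subgroup then has a finite normalizer. The letters $\gamma$ and $C$ denote positive constants which may change from line to line.

Tiles and kinds of edges are now indexed by the pairs $i=(\sigma,S)$, where $S$ is a subgroup of $G_\sigma$ up to conjugacy in $G_\sigma$. Put $\epsilon_i=\epsilon_\sigma$, and note that $a_i=[N_{G_\sigma}(S):S]$. In a $G$-set of type $\xi$ with $n$ points, let $\xi_i$ be the number of $G_\sigma$-orbits isomorphic to $S\backslash G_\sigma$. Then $x_i=a_i\xi_i$ is the number of points whose stabilizer in $G_\sigma$ is exactly $S$. Let $f_L$ be the number of fixed points of a finite subgroup $L$. M\"obius inversion in the subgroup lattice gives
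\begin{equation}\label{eq: mobius}
x_i=f_S+\sum_{S<S'\le G_\sigma}\mu(S,S')f_{S'}.
\end{equation}

Let $I_L$ be the set of pairs $(\sigma,S)$ with $S$ conjugate to $L$ in $G$. These pairs correspond to the cells of $N_G(L)\backslash T^L$, where $T^L$ is the subtree fixed by $L$, and $a_i$ is the order of the corresponding stabilizer in $N_G(L)/L$. If $L\ne1$, then $T^L$ and its quotient are finite trees. Therefore
\begin{equation}\label{eq: euler}
\sum_{i\in I_L}\epsilon_i=1,\quad\sum_{i\in I_L}\frac{\epsilon_i}{a_i}=\frac1{[N_G(L):L]}\quad(L\ne1),\qquad
\sum_{i\in I_1}\epsilon_i=1-b,\quad\sum_{i\in I_1}\frac{\epsilon_i}{a_i}=\chi(G).
\end{equation}
By \eqref{eq: mobius}, a real vector is balanced exactly when its numbers of fixed points agree on the two images of each subgroup of each $G_e$. As the trees $T^L$ are connected, the $f_L$, one for each conjugacy class in $G$, form a system of linear coordinates on $\Lambda\otimes\R$.

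Put $y_L=n^{1/|L|}$ and
$$D_L(x)=x\log\frac x{y_L}-x+y_L\ge0,\qquad\Delta_L=\sum_{i\in I_L}\frac{\epsilon_i}{a_i}D_L(x_i),\qquad\Delta=\sum_L\Delta_L.$$
Counting points gives $\sum_L\sum_{i\in I_L}\epsilon_i\xi_i/|L|=\chi(G)n$. With Stirling's formula, \eqref{eq: h} and \eqref{eq: euler}, this yields
\begin{equation}\label{eq: stirling}
h(\xi)=\Phi_0(n)\,e^{-\Delta}\,\Pi(\xi),\qquad\text{where }\ \Phi_0(n)=\Big(\frac ne\Big)^{-\chi(G)n}\exp\Big(\sum_{L\ne1}\frac{y_L}{[N_G(L):L]}\Big).
\end{equation}
Here $\Pi(\xi)=n^{\O(1)}$ in all cases, and $\Pi(\xi)\sim\prod_i(2\pi\xi_i)^{-\epsilon_i/2}$ if all the $\xi_i$ tend to infinity.

We need two lower bounds on $\Delta$. The first is local. Let $t_L=(f_L-y_L)/\sqrt{y_L}$, so that $t_1=0$, and let $\delta_L=\max_{L'>L}f_{L'}$. An empty maximum is taken to be $0$. Suppose that $y_L/2\le f_L\le2y_L$ and $\delta_L=o(y_L)$. Then $D_L(f_L)\ge t_L^2/4$, and by \eqref{eq: mobius} and Taylor's formula, $D_L(x_i)=D_L(f_L)+\O(|t_L|\delta_L/\sqrt{y_L}+\delta_L^2/y_L)$ for $i\in I_L$. Using \eqref{eq: euler}, we get
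\begin{equation}\label{eq: local}
\Delta_L\ge\gamma t_L^2-C\delta_L^2/y_L.
\end{equation}
The second bound holds for all types.

\begin{lemma}\label{lem: clusters}
Fix $k\ge1$. Let $f^{(k)}=\max_{|L|\ge k}f_L$ and $F_k=\max(f^{(k)},n^{1/k})$. Then
$$\sum_{|L|\ge k}\Delta_L\ \ge\ \gamma f^{(k)}\log\frac{F_k}{n^{1/k}}+\gamma f^{(k+1)}\log n-CF_k.$$
\end{lemma}

\begin{proof}
If $|L|\ge k$ and $i\in I_L$, then $x_i,y_L\le F_k$, so $D_L(x_i)=x_i\log(F_k/y_L)+\O(F_k)$. Take a cover of type $\xi$. Its cells whose stabilizers have order at least $k$ form a subgraph. Each component $Z$ of this subgraph is a graph of groups, whose fundamental group $J_Z\le G$ acts on a subtree of $T$ with quotient $Z$. Let $E(Z)$ be the number of vertices of $Z$ minus its number of edges. Then
$$\sum_{|L|\ge k}\Delta_L=\sum_Z\big(E(Z)\log F_k-\chi(J_Z)\log n\big)+\O(F_k).$$

Suppose first that $J_Z$ is finite, which forces $k\ge2$. Then $Z$ is a tree. It has boundedly many cells, because its lift is covered by the trees $T^g$ with $g\in J_Z\setminus\{1\}$. Its contribution is $\log F_k-(\log n)/|J_Z|$. This is at least $\log(F_k/n^{1/k})$, and it is at least $\gamma\log n$ if some stabilizer in $Z$ has order greater than $k$.

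Suppose now that $J_Z$ is infinite, so that $\chi(J_Z)\le0$. Brown's formula \cite{Brown} states that $E(Z)$ is the sum of $\chi(C_{J_Z}(g))$ over the conjugacy classes of torsion elements $g$ of $J_Z$. Thus
$$E(Z)=\chi(J_Z)+\psi,\qquad\text{where }\ \psi=\sum_{[g]\ne1}\frac1{|C_{J_Z}(g)|}.$$
These centralizers have bounded order and the trees $T^g$ have bounded size. So $\psi$ is at least $\gamma$ times the number of cells of $Z$ with non-trivial stabilizer. The contribution of $Z$ is
$$-\chi(J_Z)\log(n/F_k)+\psi\log F_k\ \ge\ \frac\psi k\log n.$$

Summing over $Z$, we get at least $\gamma\log(F_k/n^{1/k})$ for each cell whose stabilizer has order at least $k$. (For $k=1$ this logarithm vanishes.) We also get at least $\gamma\log n$ for each cell whose stabilizer has order greater than $k$. There are at least $\gamma f^{(k)}$ cells of the first sort and $\gamma f^{(k+1)}$ of the second.
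\end{proof}

\begin{lemma}\label{lem: locate}
Consider a sequence of types, of sizes $n\to\infty$, such that $\Delta\le A\log n$ for a constant $A$. Then $f_L\sim y_L$ for every $L$.
\end{lemma}

\begin{proof}
We show by induction on $k$ that $f_L\sim y_L$ for $|L|\le k$, and that $f^{(k+1)}=o(n^{1/k})$. For $k=1$ we have $f_1=n$, and Lemma~\ref{lem: clusters} gives $f^{(2)}=\O(n/\log n)$.

Let $k\ge2$ and $|L|<k$. A finite group which properly contains $L$ has order at least $2|L|$. The induction hypothesis thus gives $\delta_L=\O(\sqrt{y_L}+f^{(k)})$ and $f^{(k)}=o(y_L)$. By \eqref{eq: local}, $\Delta_L\ge-o(F_k)$. It follows that
$$\sum_{|L|\ge k}\Delta_L\le o(F_k).$$
Lemma~\ref{lem: clusters} now shows that $F_k=\O(n^{1/k})$ and $f^{(k+1)}=\O(n^{1/k}/\log n)$. Applied with $k+1$, it shows that $\sum_{|L|>k}\Delta_L\ge-CF_{k+1}=-o(n^{1/k})$. Hence $\sum_{|L|=k}\Delta_L\le o(n^{1/k})$.

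If $|L|=k$ and $i\in I_L$, then $f_L=\O(y_L)$ and $x_i=f_L+o(y_L)$. So $\Delta_L=D_L(f_L)/[N_G(L):L]+o(y_L)$. As the $D_L$ are non-negative, each $D_L(f_L)$ is $o(y_L)$. This means that $f_L\sim y_L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: explicit}]
Consider the region where $y_L/2\le f_L\le2y_L$ for all $L$. By Lemma~\ref{lem: locate} and \eqref{eq: stirling}, the types outside it contribute $\O(n^{-A}\Phi_0(n))$ to $h_n$, for every $A$.

Inside the region, $\delta_L=\O(\sqrt{y_L})$. So $\xi_i$ is of order $y_L$ for $i\in I_L$, and in particular every point of $\Lambda$ of size $n$ in the region is a type. By \eqref{eq: local}, $\Delta\ge\gamma\sum t_L^2-C$. By \eqref{eq: euler}, $\Pi(\xi)$ is of order $n^{(b-1)/2}\prod_{L\ne1}y_L^{-1/2}$.

When the $t_L$ stay bounded, $\Pi(\xi)$ is equivalent to a fixed multiple of this last quantity, and \eqref{eq: mobius} gives
$$\Delta=\sum_L\sum_{i\in I_L}\frac{\epsilon_i}{2a_i}(t_L-\nu_i)^2+o(1),$$
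where $\nu_{(\sigma,S)}$ is the number of subgroups of $G_\sigma$ containing $S$ with index $2$.

The vectors $(f_L)_{L\ne1}$ of the points of $\Lambda$ of size $n$ form a coset of a fixed lattice of full rank. This set is never empty, because of the trivial action. The sum of \eqref{eq: stirling} over the region is therefore a Riemann sum, with mesh of order $y_L^{-1/2}$ in the variable $t_L$, for a convergent Gaussian integral. By dominated convergence, $h_n\sim Cn^{(b-1)/2}\Phi_0(n)$, and the $t_L$ are tight for the weights $h(\xi)/h_n$.

In particular $h_{n-k}=o(h_n)$ for every $k\ge1$. By \eqref{eq: giant}, $c_n\sim h_n$. Since $s_n=nc_n$, both statements follow.
\end{proof}

\subsection{Two examples with infinite centralizers}\label{sec: examples}

Both examples are in the index model. The first shows that the limits in Theorem~\ref{thm: convergence} need not be $0$ or $1$.

\begin{example}\label{ex: half}
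Let $G=(\Z_2\times\Z)*\Z$, and let $g$ be the generator of $\Z_2$. For each $k\le n$ with the parity of $n$, there are exactly $n!^2$ actions on $\{1,\dots,n\}$ in which $g$ has $k$ fixed points. Thus $h_n=n!\,(\lfloor n/2\rfloor+1)$, and $c_n\sim h_n$ by \eqref{eq: giant}. The proportion of cosets of $H_n$ fixed by $g$ is asymptotically uniform in $[0,1]$, and the probability that $g\in H_n$ tends to $1/2$.
\end{example}

The second shows that residue classes are needed in Theorem~\ref{thm: main}.

\begin{example}\label{ex: periodic}
Let $p$ be a large prime and $m=p(p+1)$. The group $P=\Z_p^2$ acts on the disjoint union of its $p+1$ quotients of order $p$, and this embeds it in the alternating group $A_m$. Let $G=A_m*_PA_m$. We claim that $s_{n+1}/s_n\to0$ along the multiples of $m$, and that $c_n/h_n\to0$ along the other integers.

Call a transitive $A_m$-set $O$ \emph{exotic} if it is neither a point nor the natural action. We first check that $|O|\ge\binom m2$, and that each $g\in P\setminus\{1\}$ fixes at most $|O|/p^2$ points. On $m$ points, $g$ has $p$ fixed points and $p$ cycles of length $p$. The number of its fixed points in $O$ is at most the order of its centralizer, hence at most $p^{3p}$. This is enough if $|O|\ge\binom m{4p}\ge(p/4)^{4p}$. Otherwise, by \cite[Theorem 5.2A]{DM}, the stabilizer of a point of $O$ lies between the pointwise and the setwise stabilizers of a $k$-subset, for some $k<4p$. As $O$ is exotic, $k\ge2$. Then $O$ maps onto the set of $k$-subsets. The proportion of these fixed by $g$ is at most $(p/m)^k$ if $k<p$, and at most $4^p/\binom mp$ otherwise. This proves both assertions.

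Put $\tau_0=(p-1)/m$. By the orbit counting lemma, an exotic tile $O$ has at most $2|O|/p^2\le\tau_0|O|/2$ ports. Let $\nu$ be the type with one natural tile on each side, so that $h(a\nu)=p^{a(p+1)}a!^{\,p-1}$. Let $n=a_0m+r$ with $0\le r<m$. Write a type of size $n$ as $\xi=a\nu+\eta$ with $\eta\in\Xi$ and $a$ maximal, and let $t=\|\eta\|$.

On one of the two sides, $\eta$ consists of $u$ one-point tiles and of exotic tiles. In \eqref{eq: h}, the $u$ edges at these one-point tiles contribute a factor $u!$, which cancels against the denominator. Every other edge of $\eta$ contributes a factor at most $n$. Using $a_0!/a!\ge(a_0/e)^{a_0-a}$, we get
$$h(\xi)\ \le\ n^{\tau_0t/2}\,h(a\nu)\ \le\ (Cn^{-\tau_0/2})^t\,n^{\tau_0m}\,h(a_0\nu).$$
The number of types $\eta$ of size $t$ is polynomial in $t$. So the types with $t\ge\binom m2$ contribute $o(h(a_0\nu))$ in total.

If $t<\binom m2$, then $\eta$ has no exotic tile, so it consists of one-point tiles on one side, and hence on both. In that case $h(\xi)=h(a\nu)/t!$, and the cover is disconnected unless $t=0$. Therefore $h_n\sim h(a_0\nu)/r!$, and $c_n=o(h(a_0\nu))$ if $r\ne0$. If $r=0$, then $c_n\sim h_n$ by \eqref{eq: giant}. This proves the claim.
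\end{example}

\subsection{Proof of Proposition~\ref{prop: sums}}\label{sec: proof sums}

This section is independent of the rest of the paper. The plan is to treat the points near the boundary by induction on the dimension. The other points matter only where the summand varies slowly. There the sum is close to an integral, and this integral can be studied by subanalytic geometry.

By \emph{subanalytic} we mean globally subanalytic, that is, definable in the real field with restricted analytic functions. This class contains the semialgebraic functions and the restriction of $\log$ to any compact subinterval of $(0,\infty)$. It is closed under composition, and under taking suprema and interiors in families. We use three known facts.
\begin{itemize}
\item[(F1)] A subanalytic subset of $\R$ is a finite union of points and intervals. A subanalytic function of one variable has a convergent Puiseux expansion near $+\infty$ \cite{vdD}.
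\item[(F2)] If the members of a subanalytic family of sets have finite volume, this volume is a polynomial in finitely many subanalytic functions of the parameters and in the logarithms of positive such functions \cite{CLR}; see also \cite{CM}.
\item[(F3)] Given finitely many subanalytic functions of $(t,n)$, defined for large $t$ and $n$, there are integers $b,M\ge1$ with the following property. Put $y=t^{-1/b}$ and $z=(t^M/n)^{1/b}$. For $y$ and $z$ small enough, each function is either zero, or a Laurent monomial in $y,z$ times a convergent power series in $y,z$ with non-zero constant term.
\end{itemize}
Fact (F3) is the preparation theorem of Lion and Rolin \cite{LR} with respect to $n$. It is read on the cell where $t$ is large and $n$ is unbounded, with the coefficients expanded by (F1).

\begin{lemma}\label{lem: laplace}
Let $(\Omega_n)$ be a subanalytic family of subsets of a Euclidean space, indexed by the large real numbers $n$, and let $a,f\ge0$ be subanalytic functions of $(n,x)$. Suppose that $\int_{\Omega_n}a\le n^C$, and that the integral of $a$ over $\{x\in\Omega_n\mid f\le1\}$ is positive. Then $\int_{\Omega_n}ae^{-f}\sim C'n^\kappa(\log n)^j$ for some $C'>0$, $\kappa\in\Q$ and $j\in\N$.
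\end{lemma}

\begin{proof}
Let $V(t,n)$ be the integral of $a$ over $\{x\in\Omega_n\mid f\le t\}$, so that
$$\int_{\Omega_n}ae^{-f}=\int_0^\infty e^{-t}V(t,n)\,dt.$$
The function $V$ is a volume. By (F2) and (F3), for small $y$ and $z$ we can write
$$V(t,n)=(yz)^{-c}\sum_{i,l}(\log t)^i(\log n)^l\,U_{il}(y,z),$$
a finite sum in which the $U_{il}$ are convergent power series, not all zero. Let $z^k$ be the highest power of $z$ dividing all of them. Let $j$ be the largest $l$ for which some $U_{il}$ is not divisible by $z^{k+1}$. Put $\kappa=(c-k)/b$ and
$$V^*(t,n)=\frac{V(t,n)}{n^\kappa(\log n)^j}.$$

The terms with $l>j$ contain an extra factor $z=t^{M/b}n^{-1/b}$. Hence, for $t$ at least some $t_0$, the function $V^*(t,n)$ tends as $n\to\infty$ to a power of $t$ times $\sum_i(\log t)^i(z^{-k}U_{ij})(y,0)$. This limit is non-zero, hence positive, for all large $t$. For the same reason, $V^*$ is bounded by a power of $t$ when $t\ge t_0$ and $z$ is small. If $t\ge t_0$ and $z$ is not small, then $n=\O(t^M)$, and the bound $V\le n^C$ gives the same conclusion.

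For $t<t_0$, we have $V^*(t,n)\le V^*(t_0,n)=\O(1)$. Moreover $V^*(t,n)$ converges, since by (F1) and (F2) the function $V(t,\cdot)$ is eventually zero or equivalent to a multiple of some $n^{\kappa'}(\log n)^{j'}$. We conclude by dominated convergence.
\end{proof}

We now prove Proposition~\ref{prop: sums} by induction on $d$. If $N$ is constant, and in particular if $d=0$, then $S$ is eventually zero. Otherwise, in suitable integral coordinates $\xi=(x_0,\dots,x_{d-1})$, we have $N=N_1x_0+N_0$ with $N_1\ge1$. A scale in $x_0$ is equivalent to a multiple of a scale in $N$. At the cost of multiplying $q$ by $N_1$, we may therefore assume that $N=x_0$, and we write $\xi=(n,x)$. We may also discard the $\ell_i$ which are constant. The hypothesis implies that $x=\O(n)$ when $n\ge1$ and all the $\ell_i$ are non-negative.

Let $W=e^\lambda\prod\ell_i!^{\,\epsilon_i}$ and $\mu=\min_i\ell_i$. Let $S_k(n)$ be the part of $S(n)$ where $\mu\le k$. Split it according to the first index $i$ such that $\ell_i\le k$, and according to the value of $\ell_i$. Each piece is a sum of the same form over a coset of a lattice of rank $d-1$. The new constraints $\ell_{i'}-k-1\ge0$, for $i'<i$, introduce no new linear part. By induction, all the $S_k$ are $q$-regular for one integer $q$, which depends only on the linear parts.

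Where $\mu>0$, define
$$\Psi=\lambda+\sum_i\epsilon_i(\ell_i\log\ell_i-\ell_i),\qquad\Pi=\prod_i(2\pi\ell_i)^{\epsilon_i/2}.$$
Then $\partial_k\Psi=\log R_k$ for $0\le k<d$, where
$$R_k=e^{\partial_k\lambda}\prod_i\ell_i^{\,\epsilon_i\partial_k\ell_i}$$
is a rational function. For $\mu\ge1$, we have $W=(1+\O(1/\mu))\,\Pi e^\Psi$. The second derivatives of $\Psi$ and the first derivatives of $\log\Pi$ are $\O(1/\mu)$.

Let $B$ be a large integer. We use the cutoff function $\phi=\min(1,\max(0,\mu/B^6-1))$, for which
\begin{equation}\label{eq: split}
S(n)=B^{-6}\sum_{k=B^6}^{2B^6-1}S_k(n)+\sum_x\phi\,|p|\,W.
\end{equation}
We will compare the last sum with the integral
$$I_B(n)=\int_{\Omega_n}\phi\,|p|\,\Pi e^\Psi\,dx,\qquad\Omega_n=\big\{x\in\R^{d-1}\ \big|\ \mu\ge B^6,\ \ |\partial_k\Psi|\le B^{-2}\text{ for }1\le k<d\big\}.$$
If $d=1$, integration over $\R^0$ is evaluation.

\begin{lemma}\label{lem: integral}
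For each $B$, the sequence $I_B(n)$ is $1$-regular.
\end{lemma}

\begin{proof}
We let $n$ be real. The family $(\Omega_n)$ is semialgebraic, because the $R_k$ are rational. A direct computation gives
$$\Psi=n\log R_0+u+\lambda(0)+\sum_i\epsilon_i\ell_i(0)\log\ell_i,\qquad\text{where }\ u=\sum_{k\ge1}x_k\log R_k-\sum_i\epsilon_i\ell_i.$$
The integrand is therefore $a\exp(n\log R_0+u)$, where $a\ge0$ is semialgebraic and polynomially bounded in $n$. On $\Omega_n$, the $R_k$ with $k\ge1$ stay in a compact subinterval of $(0,\infty)$. So $u$ is subanalytic there, and $|u|\le C_0n$ for a constant $C_0$.

Replace $\Omega_n$ by the interior of $\{x\in\Omega_n\mid a>0\}$. This does not change the integral. If the new set is empty for large $n$, we are done. Otherwise it is non-empty for all large $n$, by (F1), and $R(n)=\sup_{\Omega_n}R_0$ is a positive semialgebraic function. Let $\Omega_n'$ be the part of $\Omega_n$ where $R_0>e^{-2C_0-1}R(n)$. On this non-empty open set, the function
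$$v=n\log(R_0/R(n))+u$$
is continuous, and it is subanalytic in $(n,x)$. Its supremum $v^*(n)$ is subanalytic and satisfies $|v^*(n)|\le C_0n$.

Lemma~\ref{lem: laplace} applies on $\Omega_n'$ with $f=v^*-v$. So the integral over $\Omega_n'$ is equivalent to
$$C'\,n^\kappa(\log n)^j\exp\big(n\log R(n)+v^*(n)\big).$$
On $\Omega_n\setminus\Omega_n'$, the exponent $n\log R_0+u$ is at most $n\log R(n)+v^*(n)-n$, so this part is negligible. Finally, (F1) shows that $n\log R(n)+v^*(n)$ is a rational multiple of $n\log n$ plus a Puiseux series which is $\O(n)$. Its exponential is thus equivalent to a multiple of a scale.
\end{proof}

\begin{lemma}\label{lem: compare}
We have $\sum_x\phi|p|W=I_B(n)+\O(S(n)/B)$, uniformly in $n$ and in large $B$.
\end{lemma}

\begin{proof}
Partition $\R^{d-1}$ into half-open cubes of side $B$ with integer corners. Only the cubes which meet $\{\mu\ge B^6\}$ contribute to either side. Within distance $\O(B^3)$ of such a cube, we have $\mu\ge B^6/2$, and the functions $\partial_k\Psi$ and $\log\Pi$ vary by $\O(B^{-3})$. Call the cube \emph{steep} if $|\partial_k\Psi|>B^{-2}$ at one of its points, for some $k\ge1$.

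We first show that steep cubes carry little mass. Let $x$ be a lattice point in one of them, and let $\zeta$ be the vector of length $B^3$ along the $k$-th axis, in the direction in which $\Psi$ increases. Let $D$ be an integer greater than $\deg p$. For $1\le l\le D$, the point $x+l\zeta$ belongs to the range of summation, and $W(x+l\zeta)\ge\frac12e^{B/2}W(x)$. The $D$-th finite difference of $p$ vanishes, so $|p(x)|\le2^D\sum_{l=1}^D|p(x+l\zeta)|$. Hence
$$(|p|W)(x)\le2^{D+1}e^{-B/2}\sum_{l=1}^D(|p|W)(x+l\zeta).$$
A given lattice point occurs on the right for boundedly many $x$. So the sum of $|p|W$ over all steep cubes is $\O(e^{-B/2}S(n))$.

Next consider a cube $Z$ which meets $\Omega_n$. On $Z$, all the $\partial_k\Psi$ with $k\ge1$ are $\O(B^{-2})$. So $\Pi e^\Psi$ is constant on $Z$ up to a factor $1+\O(1/B)$, and $\phi$ is constant up to an additive error $\O(1/B)$. By rescaling and by the equivalence of norms on polynomials of bounded degree, the supremum of $|\nabla_xp|$ on $Z$ is $\O(1/B)$ times the mean of $|p|$ on $Z$. Thus $\int_Z|p|=(1+\O(1/B))\sum_Z|p|$, where the sum is over the lattice points of $Z$. Therefore
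\begin{equation}\label{eq: cube}
\int_Z\phi|p|\,\Pi e^\Psi=\sum_Z\phi|p|W+\O\Big(\frac1B\sum_Z|p|W\Big).
\end{equation}

If $Z$ is not steep, then $\phi$ vanishes on $Z\setminus\Omega_n$, and the left side of \eqref{eq: cube} is the contribution of $Z$ to $I_B(n)$. If $Z$ is steep, \eqref{eq: cube} shows that this contribution is $\O(\sum_Z|p|W)$. Summing over the cubes proves the lemma.
\end{proof}

We can now finish the proof of Proposition~\ref{prop: sums}. By \eqref{eq: split} and Lemmas~\ref{lem: integral} and~\ref{lem: compare}, for every large $B$ there is a $q$-regular sequence $S^{(B)}$ such that
$$S(n)=(1+\O(1/B))\,S^{(B)}(n),$$
uniformly in $n$. Fix a residue class modulo $q$ on which $S$ is not eventually zero. On this class, the sequences $S^{(B)}$ are within a bounded factor of each other, so they all have the same scale $\Sigma$. The upper and lower limits of $S/\Sigma$ along the class are then positive and finite, and their ratio is $1+\O(1/B)$ for every large $B$. They are therefore equal, and $S$ is $q$-regular. \qed

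{\small
\begin{thebibliography}{99}

\bibitem{BJ}
M.~Barbieri and U.~Jezernik.
\newblock Strong convergence of random representations of free products of finite groups.
\newblock \texttt{arXiv:2602.11905}, 2026.

\bibitem{Bass}
H.~Bass.
\newblock Covering theory for graphs of groups.
\newblock {\em J. Pure Appl. Algebra}, 89:3--47, 1993.

\bibitem{BMNVW}
F.~Bassino, A.~Martino, C.~Nicaud, E.~Ventura, and P.~Weil.
\newblock Statistical properties of subgroups of free groups.
\newblock {\em Random Struct. Algorithms}, 42:349--373, 2013.

\bibitem{BNW08}
F.~Bassino, C.~Nicaud, and P.~Weil.
\newblock Random generation of finitely generated subgroups of a free group.
\newblock {\em Internat. J. Algebra Comput.}, 18:375--405, 2008.

\bibitem{BNW21}
F.~Bassino, C.~Nicaud, and P.~Weil.
\newblock Statistics of subgroups of the modular group.
\newblock {\em Internat. J. Algebra Comput.}, 31:1691--1751, 2021.

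\bibitem{BNW23}
F.~Bassino, C.~Nicaud, and P.~Weil.
\newblock Silhouettes and generic properties of subgroups of the modular group.
\newblock \texttt{arXiv:2311.08021}, 2023.

\bibitem{BT}
G.~Baumslag and T.~Taylor.
\newblock The centre of groups with one defining relator.
\newblock {\em Math. Ann.}, 175:315--319, 1968.

\bibitem{Bender}
E.~A. Bender.
\newblock An asymptotic expansion for the coefficients of some formal power series.
\newblock {\em J. London Math. Soc. (2)}, 9:451--458, 1975.

\bibitem{Brown}
K.~S. Brown.
\newblock Complete Euler characteristics and fixed-point theory.
\newblock {\em J. Pure Appl. Algebra}, 24:103--121, 1982.

\bibitem{CM}
R.~Cluckers and D.~J. Miller.
\newblock Stability under integration of sums of products of real globally subanalytic functions and their logarithms.
\newblock {\em Duke Math. J.}, 156:311--348, 2011.

\bibitem{CLR}
G.~Comte, J.-M. Lion, and J.-P. Rolin.
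\newblock Nature log-analytique du volume des sous-analytiques.
\newblock {\em Illinois J. Math.}, 44:884--888, 2000.

\bibitem{Conder}
M.~D.~E. Conder.
\newblock Generators for alternating and symmetric groups.
\newblock {\em J. London Math. Soc. (2)}, 22:75--86, 1980.

\bibitem{DM}
J.~D. Dixon and B.~Mortimer.
\newblock {\em Permutation groups}.
\newblock Springer, 1996.

\bibitem{vdD}
L.~van~den Dries.
\newblock A generalization of the Tarski--Seidenberg theorem, and some nondefinability results.
\newblock {\em Bull. Amer. Math. Soc.}, 15:189--193, 1986.

\bibitem{Garoufalidis}
S.~Garoufalidis.
\newblock $G$-functions and multisum versus holonomic sequences.
\newblock {\em Adv. Math.}, 220:1945--1955, 2009.

\bibitem{Hall}
M.~Hall, Jr.
\newblock Subgroups of finite index in free groups.
\newblock {\em Canad. J. Math.}, 1:187--190, 1949.

\bibitem{KPS}
A.~Karrass, A.~Pietrowski, and D.~Solitar.
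\newblock Finite and infinite cyclic extensions of free groups.
\newblock {\em J. Austral. Math. Soc.}, 16:458--466, 1973.

\bibitem{LR}
J.-M. Lion and J.-P. Rolin.
\newblock Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles.
\newblock {\em Ann. Inst. Fourier}, 47:859--884, 1997.

\bibitem{LS}
A.~Lubotzky and D.~Segal.
\newblock {\em Subgroup growth}.
\newblock Birkh\"auser, 2003.

\bibitem{ME}
L.~Markus-Epstein.
\newblock Stallings foldings and subgroups of amalgams of finite groups.
\newblock {\em Internat. J. Algebra Comput.}, 17:1493--1535, 2007.

\bibitem{Muller91}
T.~M\"uller.
\newblock Combinatorial aspects of finitely generated virtually free groups.
\newblock {\em J. London Math. Soc. (2)}, 44:75--94, 1991.

\bibitem{Muller96}
T.~M\"uller.
\newblock Subgroup growth of free products.
\newblock {\em Invent. Math.}, 126:111--131, 1996.

\bibitem{MSP}
T.~M\"uller and J.-C. Schlage-Puchta.
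\newblock Classification and statistics of finite index subgroups in free products.
\newblock {\em Adv. Math.}, 188:1--50, 2004.

\bibitem{Newman}
M.~Newman.
\newblock Asymptotic formulas related to free products of cyclic groups.
\newblock {\em Math. Comp.}, 30:838--846, 1976.

\bibitem{PZ}
D.~Puder and T.~Zimhoni.
\newblock Local statistics of random permutations from free products.
\newblock {\em Int. Math. Res. Not. IMRN}, 2024.

\bibitem{SP}
J.-C. Schlage-Puchta.
\newblock The subgroup growth spectrum of virtually free groups.
\newblock {\em Israel J. Math.}, 177:229--251, 2010.

\bibitem{Serre}
J.-P. Serre.
\newblock {\em Trees}.
\newblock Springer, 1980.

\bibitem{Stallings}
J.~R. Stallings.
\newblock Topology of finite graphs.
\newblock {\em Invent. Math.}, 71:551--565, 1983.

\end{thebibliography}
}

\end{document}
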